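# Contact fundamental solutions up to the cut time, and semiconcavity of the cut time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheng, Hu and Wang proved that the fundamental solution of Herglotz' variational problem is semiconvex and C^{1,1} for a short, unspecified time. Under the same hypotheses we show that it is as smooth as the Lagrangian, jointly in all variables, up to the cut time τ, and that semiconvexity fails at τ. We then find the optimal regularity of τ: it is α-Hölder for C^{2,α} Lagrangians and semiconcave for C^{3,1} Lagrangians, with no assumption on conjugate points. In particular, the cut time of every smooth closed Riemannian manifold is semiconcave, and all its injectivity domains are semiconvex.

## 1. Introduction

### 1.1 Setting

Let $L(x,v,u)$ be a $C^2$ function on $\mathbb R^n\times\mathbb R^n\times\mathbb R$ such that:

- **(L1)** $L_{vv}$ is positive definite;
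- **(L2)** $\Theta_0(|v|)-c_0\le L(x,v,0)\le\Theta_1(|v|)+c_1$, with $\Theta_0,\Theta_1\ge0$ superlinear;
- **(L3)** $|L_u|\le K$.

These are the hypotheses of [CHW]. Strict convexity is used there in the sense (L1), which is what makes $H=\sup_v(p\cdot v-L)$ of class $C^2$.

For a piecewise $C^1$ curve $\eta:[0,t]\to\mathbb R^n$, let $z_\eta$ solve $\dot z=L(\eta,\dot\eta,z)$ with $z(0)=u$. The fundamental solution $h$ is defined by
$$u+h(t,x,y,u)=U(t,x,y,u):=\inf\{z_\eta(t):\eta(0)=x,\ \eta(t)=y\}$$
on $\mathcal D=(0,\infty)\times\mathbb R^n\times\mathbb R^n\times\mathbb R$.

We use the following result of [CCWY, CCJWY]. *The infimum is attained. Every minimizer $\xi$ is $C^2$ and, together with $z=z_\xi$ and $p=L_v(\xi,\dot\xi,z)$, solves*
$$\dot\xi=H_p,\qquad \dot p=-H_x-H_up=L_x+L_up,\qquad \dot z=p\cdot H_p-H=L.\tag{1}$$

For $\theta=(x,v,u)$, let $(\xi_\theta,p_\theta,z_\theta)$ be the solution of (1) starting at $(x,L_v(\theta),u)$. We do not assume that the flow is complete. Let $\mathcal O$ be the open set of $(t,\theta)$, $t>0$, for which this solution exists on $[0,t]$. Put
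$$E:\mathcal O\to\mathcal D,\qquad E(t,\theta)=(t,x,\xi_\theta(t),u).$$

Let $\mathcal M\subset\mathcal O$ be the set where $\xi_\theta|_{[0,t]}$ is a minimizer. The **cut time** is
$$\tau(\theta)=\inf\{t:(t,\theta)\in\mathcal O\setminus\mathcal M\},\qquad \inf\emptyset=+\infty.$$
Finally, set
$$\mathcal I=\{(t,\theta)\in\mathcal O:t<\tau(\theta)\},\qquad \mathcal R=E(\mathcal I),\qquad \operatorname{Cut}=\mathcal D\setminus\mathcal R.$$

### 1.2 Previous results

**Contact Lagrangians.** Main Result 2 of [CHW] concerns cones $|y-x|<\lambda t$, $|u|<\delta$, $t<t_{\lambda,\delta}$, with $t_{\lambda,\delta}$ small. There $h$ is semiconcave, semiconvex and locally $C^{1,1}$ in $(t,y,u)$, and uniformly convex in $y$. It is convex in $t$ if the speed of the minimizers exceeds a fixed constant. The sequel [CCS] extends short-time estimates to time-dependent Lagrangians on closed manifolds. It also shows that the short-time endpoint map is a diffeomorphism, and studies cut loci of viscosity solutions and the propagation of singularities from them.

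**Problems without $u$-dependence.** Here the link between cut points and failure of semiconvexity is known [CMS, CF, CCHW]. The strongest results I know on the regularity of the cut time are the following.

- It is locally Lipschitz, by Itoh–Tanaka [IT] for smooth metrics and by Li–Nirenberg [LN] and Castelpietra–Rifford [CR] for $C^{2,1}$ data. These papers allow submanifolds or boundaries as sources, whereas we consider point sources.
- The first *conjugate* time is locally semiconcave for $C^{3,1}$ data [CR].
- The cut time is locally semiconcave where it is strictly smaller than the conjugate time. See [Me, Proposition 1.2], which proves the Lorentzian version.
- On surfaces, injectivity domains are semiconvex under a convexity assumption on the tangent focal cut locus (Figalli–Rifford–Villani [FRV]). In any dimension, a recent preprint [OA] obtains their convexity under the weak Ma–Trudinger–Wang condition.
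- For domains in Minkowski spaces, Crasta–Malusa [CM] prove Hölder rectifiability of the cut locus.

### 1.3 Results

The first theorem replaces the short-time cone of [CHW] by the largest possible set.

**Theorem A.** *Let $L\in C^k$, $k\ge2$, satisfy (L1)–(L3).*

**(a)** *The cut time is positive, the set $\{\tau<\infty\}$ is open, and $\tau$ is continuous on it. The map $E:\mathcal I\to\mathcal R$ is a $C^{k-1}$ diffeomorphism of open sets. On $\mathcal R$ the minimizer is unique, and $h$ is $C^k$ jointly in $(t,x,y,u)$.*

**(b)** *For every compact set in $\mathcal D$ there is $C$ such that, at its points $E(t,\theta)$ with $(t,\theta)\in\mathcal I$,*
$$-C\Big(1+\frac1{\tau(\theta)-t}\Big)I\le D_y^2h\le CI.$$

**(c)** *At every point of $\operatorname{Cut}$,*
$$\liminf_{b\to0}\frac{h(t,x,y+b,u)+h(t,x,y-b,u)-2h(t,x,y,u)}{|b|^2}=-\infty.$$

**(d)** *For every $(t,x,u)$, the closed set $\{y:(t,x,y,u)\in\operatorname{Cut}\}$ is Lebesgue null.*

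Thus $\tau$ is the exact lifespan of regularity along each characteristic. Our main result describes how it depends on the characteristic.

**Theorem B.** *Assume (L1)–(L3), and let $0<\alpha\le1$.*

**(a)** *If $L\in C^{2,\alpha}_{\rm loc}$, then $\tau$ is locally $\alpha$-Hölder on $\{\tau<\infty\}$.*

**(b)** *If $L\in C^{3,\alpha}_{\rm loc}$, then every point of $\{\tau<\infty\}$ is the centre of a ball $N$ with the following property. There is $C$ such that each $\theta\in N$ admits a vector $\ell_\theta$ with*
$$\tau(\theta')\le\tau(\theta)+\ell_\theta\cdot(\theta'-\theta)+C|\theta'-\theta|^{1+\alpha}\qquad(\theta'\in N).\tag{2}$$
*In particular, if $L\in C^{3,1}_{\rm loc}$, then $\tau$ is locally semiconcave with linear modulus, jointly in $(x,v,u)$.*

**(c)** *The exponents in (a) and (b) are optimal.*

To my knowledge, (b) is new even for smooth Riemannian metrics, and (a) is new when $L$ depends on $u$ or $\alpha<1$.

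**Corollary C.** *If $L\in C^{2,\alpha}_{\rm loc}$, then for every $(x,u)$ the set $\{(t,y):(t,x,y,u)\in\operatorname{Cut}\}$ has locally finite $\mathcal H^{n+1-\alpha}$ measure in $(0,\infty)\times\mathbb R^n$.*

**Corollary D.** *On a smooth closed connected Riemannian manifold $M$, the cut time is semiconcave on the unit tangent bundle. The injectivity domains $I(x)\subset T_xM$ are uniformly semiconvex: there is $C$ such that each $v\in\partial I(x)$ admits a unit vector $\nu$ with*
$$\langle\nu,v'-v\rangle\le C|v'-v|^2\qquad\text{for all }v'\in I(x).$$

This removes both the dimension restriction and the convexity assumption of [FRV].

We also sharpen the short-time estimates of [CHW].

**Proposition E.** *Let $L\in C^2$ satisfy (L1)–(L3), and let $A>0$. There are $t_A,c,C>0$ such that the cone*
$$0<t<t_A,\qquad |x|,|u|\le A,\qquad |y-x|\le At$$
*lies in $\mathcal R$. On it, for every vector $\zeta=(t',x',y',u')$,*
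$$|D^2h[\zeta,\zeta]|\le\frac Ct\big(t'^2+|y'-x'|^2\big)+Ct\big(|x'|^2+u'^2\big),\tag{3}$$
$$tD_y^2h=L_{vv}\Big(x,\frac{y-x}t,u\Big)+o(1)\quad\text{uniformly as }t\to0,\tag{4}$$
$$h_{tt}\ge c\,|y-x|^2t^{-3}-C.\tag{5}$$

So convexity in $t$ requires only an average speed of order $\sqrt t$. This order is optimal (§7).

### 1.4 Method

The proof of Theorem B does not distinguish conjugate from nonconjugate cut points. We add a finite displacement $w$ to an extremal and divide the change of action by $\|w\|^2$. The resulting functions of $(t,\theta)$ are uniformly regular, even as $w\to0$ (Lemma 5). Just after the cut time, one of them is negative by an amount proportional to the elapsed time (Lemma 6).

The normalization is analogous to the two-point function for the inscribed radius of a hypersurface [An, Br]. Lemma 6 is a quantitative form of classical corner cutting; a linearized version, for the index form, is used in [IT]. Theorem A adapts the ideas of [CMS, CF] to the contact setting.

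## 2. Preliminaries

Throughout, $\|\phi\|=\sup|\phi|+\sup|\dot\phi|$. Constants may change from line to line. If $L\in C^k$, then $H\in C^k$, and $\xi_\theta(t),\dot\xi_\theta(t),p_\theta(t),z_\theta(t)$ are $C^{k-1}$ in $(t,\theta)$, including at $t=0$.

Let $X$ be the space of piecewise $C^1$ maps $w:[0,1]\to\mathbb R^n$ with $w(0)=w(1)=0$. For $w\in X\setminus\{0\}$, define a continuous function on $\mathcal O$ by
$$f_w(t,\theta)=\frac{z_\eta(t)-z_\theta(t)}{\|w\|^2},\qquad \eta(s)=\xi_\theta(s)+w(s/t).$$
Then
$$\mathcal M=\bigcap_w\{f_w\ge0\},\tag{6}$$
so $\mathcal M$ is closed in $\mathcal O$.

The final value of a scalar ODE is strictly increasing in its initial value. Hence an initial piece of a minimizer is a minimizer, and
$$\mathcal M=\{(t,\theta)\in\mathcal O:t\le\tau(\theta)\}.$$

The following a priori bound is known [CCJWY]; we include the short proof.

**Lemma 1.** *If $t,|x|,|u|\le A$ and $|y-x|\le At$, then every minimizer satisfies $|\xi|+|\dot\xi|+|p|+|z|\le C(A)$. The map $E:\mathcal M\to\mathcal D$ is onto and proper.*

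*Proof.* Comparison with the straight segment gives $z(t)\le u+Ct$. Along the minimizer,
$$\dot z\ge\Theta_0(|\dot\xi|)-c_0-K|z|\ge-c_0-K|z|.$$
Comparison forward from $0$ bounds $z$ below, and comparison backward from $t$ bounds it above. Integrating the first inequality then gives $\int_0^t|\dot\xi|\le Ct$. So $\xi$ is bounded, and $\dot\xi$, $p$ and $H$ are bounded at some time.

By (1), $\frac d{ds}H=-H_uH$, and $|H_u|\le K$. Thus $H$ is bounded on $[0,t]$. Since $H\ge|p|-\max_{|v|\le1}L(\xi,v,z)$, both $p$ and $\dot\xi=H_p$ are bounded.

Surjectivity is the existence of minimizers. If $a_j\in\mathcal M$ and $E(a_j)$ converges in $\mathcal D$, the corresponding trajectories stay in a fixed compact set. A subsequence of $a_j$ therefore converges to a point of $\mathcal O$, which lies in $\mathcal M$ by (6). ∎

**Lemma 2.** *Let $(\xi,p,z)$ solve (1) on $[s_0,s_1]$, and put $\mu=\exp\int_{s_0}^{s_1}L_u$. Let $\phi$ be piecewise $C^1$, and let*
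$$\dot{\tilde z}=L(\xi+\phi,\dot\xi+\dot\phi,\tilde z),\qquad \tilde z(s_0)=z(s_0)+\kappa.$$
*Then*
$$\tilde z(s_1)-z(s_1)=p(s_1)\cdot\phi(s_1)+\mu\big(\kappa-p(s_0)\cdot\phi(s_0)\big)+O\big((s_1-s_0)(\|\phi\|^2+\kappa^2)\big).$$
*The implied constant depends only on $L$ and on upper bounds for $s_1-s_0$, $\sup|(\xi,p,z)|$, $\|\phi\|$ and $|\kappa|$.*

*Proof.* Put $\zeta=\tilde z-z$. Gronwall's inequality gives $|\zeta|\le C(|\kappa|+\|\phi\|)$. By Taylor's formula,
$$\dot\zeta=L_x\cdot\phi+p\cdot\dot\phi+L_u\zeta+O(\|\phi\|^2+\kappa^2).$$
Since $\dot p=L_x+L_up$, this becomes
$$\frac d{ds}(\zeta-p\cdot\phi)=L_u(\zeta-p\cdot\phi)+O(\|\phi\|^2+\kappa^2).$$
Integrating this linear equation proves the lemma. ∎

We use three consequences.

**Moving the endpoint.** On $[0,t]$ take $\phi(s)=sb/t$ and $\kappa=0$. For bounded $b$ and $1/t$, the final value is
$$z(t)+p(t)\cdot b+O(|b|^2).\tag{7}$$

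**Returning to the extremal.** On $[t,t+\delta]$, with $0<\delta\le1$, take $\phi(s)=(t+\delta-s)b/\delta$. For bounded $b/\delta$ and $\kappa$, the final value is
$$z(t+\delta)+\mu\big(\kappa-p(t)\cdot b\big)+O\big(|b|^2/\delta+\delta\kappa^2\big),\qquad e^{-K}\le\mu\le e^K.\tag{8}$$

**Varying the extremal.** Take $\phi=\xi_{\theta'}-\xi_\theta$ on $[0,t]$ and let $\theta'\to\theta$. Together with $\dot z=p\cdot\dot\xi-H$, this gives an identity of 1-forms on $\mathcal O$:
$$d\big(z_\theta(t)\big)=p_\theta(t)\cdot d\big(\xi_\theta(t)\big)-H\,dt+\mu\big(du-p_\theta(0)\cdot dx\big).\tag{9}$$
Here $H$ is evaluated at time $t$, and $\mu=\exp\int_0^tL_u$.

**Lemma 3.** *For each $A$ there is $t_A>0$ such that $(t,\theta)\in\mathcal I$ whenever $|\theta|\le A$ and $0<t<t_A$.*

*Proof.* The average velocity
$$\bar v(t,\theta)=\frac{\xi_\theta(t)-x}{t}=\int_0^1\dot\xi_\theta(t\sigma)\,d\sigma$$
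is $C^1$ up to $t=0$, where it equals $v$. Thus $\partial_v\bar v\to I$ locally uniformly as $t\to0$. For small $t$ and bounded $(x,u)$, the map $v\mapsto\xi_\theta(t)$ is therefore injective on any prescribed ball.

If $|\theta|\le A$ and $t$ is small, then $|\bar v|\le A+1$. By Lemma 1, a minimizer for $E(t,\theta)$ has initial velocity in a fixed ball. By injectivity, that velocity is $v$. Hence $(t,\theta)\in\mathcal M$ for all sufficiently small $t$, uniformly in $|\theta|\le A$. ∎

## 3. Proof of Theorem A

Fix $(t,x,u)$ and write $V=U(t,x,\cdot,u)$. If $p$ is the final momentum of any minimizer ending at $y$, then (7) gives
$$V(y+b)\le V(y)+p\cdot b+C|b|^2\qquad(|b|\le1).\tag{10}$$
By Lemma 1, $p$ and $C$ are bounded on compact subsets of $\mathcal D$. So $V$ is locally Lipschitz and locally semiconcave, with locally uniform constants.

**Lemma 4.** *Let $a=(t,\theta)\in\mathcal M$ and $y=\xi_\theta(t)$. The following are equivalent.*

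1. *$t<\tau(\theta)$.*
2. *For some $C$ and all small $b$, $V(y+b)+V(y-b)-2V(y)\ge-C|b|^2$.*
3. *The curve $\xi_\theta$ is the only minimizer for $E(a)$, and $\partial_v\xi_\theta(t)$ is invertible.*
4. *The point $a$ is interior to $\mathcal M$.*

*Proof.* **1 ⇒ 2.** Choose $0<\delta\le1$ with $(t+\delta,\theta)\in\mathcal M$. For $|b|\le\delta$, follow a minimizer to $y+b$ and then return to $\xi_\theta$ as in (8). Here $\kappa=V(y+b)-V(y)=O(|b|)$. The final value cannot be less than $z_\theta(t+\delta)$. Therefore
$$V(y+b)\ge V(y)+p_\theta(t)\cdot b-C|b|^2/\delta.\tag{11}$$
Add the inequalities for $b$ and $-b$.

**2 ⇒ 3.** Condition 2 and (10), applied to $\pm b$, give
$$V(y+b)=V(y)+p\cdot b+O(|b|^2)\tag{12}$$
for the final momentum $p$ of every minimizer. All minimizers thus have the same final state $(y,DV(y),V(y))$. They coincide by uniqueness for (1).

Suppose $\partial_v\xi_\theta(t)e=0$ with $e\ne0$. Let $(y_\varepsilon,p_\varepsilon,z_\varepsilon)$ be the state at time $t$ of the extremal with data $(x,v+\varepsilon e,u)$. Primes denote $\varepsilon$-derivatives.

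By (9), $z_\varepsilon'=p_\varepsilon\cdot y_\varepsilon'$. So $y_0'=0$ and $z_0'=0$. The Legendre map and the flow are local diffeomorphisms, hence $p_0'\ne0$. Moreover, $y_\varepsilon-y=o(\varepsilon)$ and
$$z_\varepsilon-z_0-p_0\cdot(y_\varepsilon-y)=\int_0^\varepsilon(p_r-p_0)\cdot y_r'\,dr=o(\varepsilon^2).$$

By (7), $V(y_\varepsilon+b)\le z_\varepsilon+p_\varepsilon\cdot b+C|b|^2$. Comparing with (12), we obtain
$$0\le(p_\varepsilon-p_0)\cdot b+C|b|^2+o(\varepsilon^2).$$
Take $b=-\varepsilon p_0'/(2C)$, divide by $\varepsilon^2$ and let $\varepsilon\to0$. This gives $0\le-|p_0'|^2/(4C)$, a contradiction.

**3 ⇒ 4.** The differential $DE(a)$ is invertible, so $E$ is injective on a neighbourhood $W$ of $a$. For $a'$ near $a$, choose $a''\in\mathcal M$ with $E(a'')=E(a')$. Properness and uniqueness of the minimizer imply $a''\to a$ as $a'\to a$. Eventually both points lie in $W$, and then $a'=a''\in\mathcal M$.

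**4 ⇒ 1** is immediate. ∎

By Lemma 4, $\mathcal I$ is open and $E|_{\mathcal I}$ is an injective local $C^{k-1}$ diffeomorphism. Uniqueness of minimizers on $\mathcal R$ also gives
$$\operatorname{Cut}=E(\mathcal M\setminus\mathcal I).\tag{13}$$
On $\mathcal I$ we have $U\circ E=z_\theta(t)$. So $h$ is $C^1$ on $\mathcal R$, and (9) yields
$$dh=-H\,dt+p_\theta(t)\cdot dy-\mu\,p_\theta(0)\cdot dx+(\mu-1)\,du.\tag{14}$$
The coefficients are $C^{k-1}$, so $h\in C^k(\mathcal R)$.

Lemma 3 gives $\tau>0$. If $\tau(\theta)<\infty$, then $(t,\theta)$ lies in the open set $\mathcal I$ for $t$ just below $\tau(\theta)$. It lies in the open set $\mathcal O\setminus\mathcal M$ for $t$ just above. Thus $\tau$ is finite near $\theta$ and continuous at $\theta$. This proves (a).

For (b), the preimage in $\mathcal M$ of a compact set is compact. Its trajectories extend, within a fixed compact set, for a uniform extra time $\delta_1\le1$. Use (10), and use (11) with $\delta=\min(\delta_1,\tau(\theta)-t)$.

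Part (c) follows from (13) and Lemma 4. By Alexandrov's theorem, the semiconcave function $V$ has a second-order expansion almost everywhere. Hence (c) implies (d). ∎

## 4. Proof of Theorem B(a) and (b)

Fix $\theta_0$ with $t_0=\tau(\theta_0)<\infty$. By Theorem A(a), we can choose $0<\rho<1$ and a closed ball $N$ centred at $\theta_0$ such that
$$Q:=[t_0-2\rho,t_0+2\rho]\times N\subset\mathcal O,\qquad |\tau-t_0|\le\rho\ \text{ on }N.$$

**Lemma 5 (uniform regularity).** *Let $L\in C^{2+m,\alpha}_{\rm loc}$ with $m\in\{0,1\}$. For each $R$, the family $\{f_w:0<\|w\|\le R\}$ is bounded in $C^{m,\alpha}(Q)$.*

*Proof.* Put $e=w/\|w\|$. For $a=(t,\theta)\in Q$ and $0\le r\le R$, let $Z(\sigma;a,r)$, $0\le\sigma\le1$, solve $\partial_\sigma Z=G(\sigma,a,r,Z)$ with $Z(0)=u$, where
$$G(\sigma,a,r,Z)=t\,L\Big(\xi_\theta(t\sigma)+re(\sigma),\ \dot\xi_\theta(t\sigma)+\frac rt\dot e(\sigma),\ Z\Big).$$
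Thus $Z(1;a,r)$ is the final value along the curve $\xi_\theta(s)+re(s/t)$.

By Lemma 2, $Z_r(1;a,0)=0$ for **every** $a\in Q$. Taylor's formula therefore gives
$$f_w(a)=\int_0^1(1-\lambda)\,Z_{rr}(1;a,\lambda\|w\|)\,d\lambda.\tag{15}$$
It remains to bound $Z_{rr}$ in $C^{m,\alpha}(Q)$. All bounds below are uniform in $\sigma$, $r$ and $e$.

The maps $a\mapsto\xi_\theta(t\sigma)$ and $a\mapsto\dot\xi_\theta(t\sigma)$ are bounded in $C^{m+1}(Q)$. Also $|e|,|\dot e|\le1$, and $t$ is bounded away from zero. By (L3), $Z$ is bounded. Differentiating its ODE up to $m+1$ times in $a$ and applying Gronwall's inequality shows that $Z$ is bounded in $C^{m+1}(Q)$.

Hence the whole argument of $L$ is bounded in $C^{m+1}(Q)$. The functions
$$G_r,\quad G_Z,\quad G_{rr},\quad G_{rZ},\quad G_{ZZ}$$
are $t$ times first or second derivatives of $L$, applied to the vectors $(e,\dot e/t,0)$ and $(0,0,1)$. Evaluated along $Z$, they are therefore bounded in $C^{m,\alpha}(Q)$.

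The same holds for $W(\sigma,s)=\exp\int_s^\sigma G_Z$. The variational equations give
$$Z_r(\sigma)=\int_0^\sigma W(\sigma,s)\,G_r\,ds,$$
$$Z_{rr}(\sigma)=\int_0^\sigma W(\sigma,s)\big(G_{rr}+2G_{rZ}Z_r+G_{ZZ}Z_r^2\big)\,ds.$$
Since $C^{m,\alpha}(Q)$ is an algebra, $Z_r$ and then $Z_{rr}$ are bounded in it. Now apply (15). ∎

**Lemma 6 (linear loss of minimality).** *Let $L\in C^2$. There are $c,R>0$ and $0<\delta_0\le\rho/2$ with the following property. For every $\theta\in N$ and $0<\delta\le\delta_0$, there is $w\in X$ with $0<\|w\|\le R$ and*
$$f_w(\tau(\theta)+2\delta,\theta)\le-c\delta.$$

*Proof.* Put $t=\tau(\theta)+\delta$ and $(\xi,p,z)=(\xi_\theta,p_\theta,z_\theta)$. Let $(\hat\xi,\hat p,\hat z)$ be a minimizing trajectory for $E(t,\theta)$. Then $\hat\xi(t)=\xi(t)$. Set
$$\Delta=z(t)-\hat z(t),\qquad q=\hat p(t)-p(t).$$
Since $t>\tau(\theta)$, we have $\Delta>0$.

By Lemma 1 and compactness of $Q$, both trajectories lie in a ball independent of $\theta$ and $\delta$. The vector field (1) is Lipschitz on this ball. Gronwall's inequality, applied backward from time $t$, gives
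$$\Delta+|q|\le C,\qquad \|\hat\xi-\xi\|_{[0,t]}\le C(\Delta+|q|).\tag{16}$$

Let $b=-\varepsilon\delta q$, with $0<\varepsilon\le1$ to be chosen. Define
$$\gamma(s)=\begin{cases}\hat\xi(s)+\dfrac st\,b,&0\le s\le t,\\[2mm] \xi(s)+\dfrac{t+\delta-s}{\delta}\,b,&t\le s\le t+\delta.\end{cases}$$
This curve is continuous and has the same endpoints as $\xi|_{[0,t+\delta]}$.

By (7), applied to $\hat\xi$, we have $z_\gamma(t)=z(t)+\kappa$ with
$$\kappa=-\Delta+\hat p(t)\cdot b+O(|b|^2).$$
As $\Delta$ and $b$ are bounded, $\kappa^2\le C(\Delta+|b|^2)$. Also $|b|/\delta\le|q|\le C$. So (8) applies and gives
$$\begin{aligned}z_\gamma(t+\delta)-z(t+\delta)&\le\mu(-\Delta+q\cdot b)+C_1\big(|b|^2/\delta+\delta\Delta\big)\\&=-(\mu-C_1\delta)\Delta-\varepsilon(\mu-C_1\varepsilon)\,\delta|q|^2.\end{aligned}$$
Here $\mu\ge e^{-K}$, and $C_1$ is independent of $\theta,\delta,\varepsilon$. Fix $\varepsilon$ and $\delta_0$ no larger than $e^{-K}/(2C_1)$. Using $\Delta\le C$ once more, we get
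$$z_\gamma(t+\delta)-z(t+\delta)\le-c_1(\Delta+\delta|q|^2)\le-c_2\,\delta(\Delta+|q|)^2<0.\tag{17}$$

Put $w(\sigma)=(\gamma-\xi)((t+\delta)\sigma)$. It is nonzero by (17). By (16) and $|b|/\delta\le|q|$,
$$\|w\|\le C(\Delta+|q|)\le R$$
for a fixed $R$. Dividing (17) by $\|w\|^2$ proves the lemma. ∎

**Proof of B(a).** Let $C_2>0$ bound the family in Lemma 5, with $m=0$ and with $R$ from Lemma 6. For distinct $\theta,\theta'\in N$, put
$$\delta=\frac{2C_2}{c}|\theta-\theta'|^\alpha.$$
If $\delta\le\delta_0$, the displacement $w$ of Lemma 6 satisfies
$$f_w(\tau(\theta)+2\delta,\theta')\le-c\delta+C_2|\theta-\theta'|^\alpha<0.$$
By (6), $\tau(\theta')\le\tau(\theta)+2\delta$. Exchanging $\theta$ and $\theta'$ gives the Hölder estimate. If $\delta>\delta_0$, the estimate follows from boundedness of $\tau$ on $N$. ∎

**Proof of B(b).** Since $C^{3,\alpha}_{\rm loc}\subset C^{2,1}_{\rm loc}$, part (a) shows that $\tau$ is Lipschitz on $N$.

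Fix $\theta\in N$ and put $a=(\tau(\theta),\theta)$. Let $w_\delta$ be given by Lemma 6. Since $a\in\mathcal M$,
$$f_{w_\delta}(a)\ge0,\qquad f_{w_\delta}(\tau(\theta)+2\delta,\theta)\le-c\delta.\tag{18}$$
By Lemma 5 with $m=1$ and the Arzelà–Ascoli theorem, $f_{w_\delta}$ converges in $C^1(Q)$ along a sequence $\delta\to0$. The limit $f$ has a $C^{1,\alpha}$ bound independent of $\theta$. From (6), (18) and the mean value theorem,
$$f\ge0\ \text{ on }\mathcal M\cap Q,\qquad f(a)=0,\qquad \partial_tf(a)\le-c/2.$$

For $\theta'\in N$, the point $(\tau(\theta'),\theta')$ lies in $\mathcal M\cap Q$, at distance at most $C|\theta'-\theta|$ from $a$. Taylor's formula gives
$$0\le\partial_tf(a)\big(\tau(\theta')-\tau(\theta)\big)+\partial_\theta f(a)\cdot(\theta'-\theta)+C|\theta'-\theta|^{1+\alpha}.$$
Dividing by $|\partial_tf(a)|\ge c/2$ yields (2), with $\ell_\theta=\partial_\theta f(a)/|\partial_tf(a)|$.

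When $\alpha=1$, inequality (2) says that $\tau-C|\theta|^2$ has an affine upper support at every point of $N$. It is therefore concave. ∎

## 5. Proofs of the corollaries

**Corollary C.** By (13) and properness, a compact part of the set in question is the image of a compact part of the graph of $\tau(x,\cdot,u)$ under the $C^1$ map $(t,v)\mapsto(t,\xi_\theta(t))$.

A compact piece of an $\alpha$-Hölder graph over $\mathbb R^n$ can be covered by $O(r^{-n}r^{\alpha-1})$ cubes of side $r$. It therefore has finite $\mathcal H^{n+1-\alpha}$ measure, and so does its image. ∎

**Corollary D.** We reduce to the Euclidean setting. Let $g$ be the metric of $M$, and embed $M$ smoothly in some $\mathbb R^n$. Choose $r>0$ so that the nearest-point projection $\pi$ is smooth on the tube of radius $3r$. Put $\psi(x)=x-\pi(x)$, and choose $\Lambda$ with $\Lambda r>\operatorname{diam}(M,g)$.

The form
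$$\pi^*g+\Lambda^2|d\psi|^2$$
is positive definite on the tube, because $d\pi+d\psi=I$. It restricts to $g$ on $M$. Choose a smooth metric $\tilde g$ on $\mathbb R^n$ that equals this form on the closed tube of radius $r$ and is Euclidean outside a compact set.

Consider a curve with endpoints in $M$. If it stays in that tube, it is at least as long as its projection to $M$. If it leaves, its length is at least $\Lambda r>\operatorname{diam}(M,g)$. Hence $d_{\tilde g}=d_g$ on $M\times M$. So geodesics of $g$ are geodesics of $\tilde g$, with the same cut times.

The smooth Lagrangian $L=\frac12\tilde g_x(v,v)$ satisfies (L1)–(L3), and $h=d_{\tilde g}^2/(2t)$. The cut time of $M$ is thus the restriction of $\tau(\cdot,\cdot,0)$ to the unit tangent bundle, where it is finite. It is semiconcave by Theorem B(b).

For the second assertion, write
$$I(x)=\{v\in T_xM:\tau(x,v,0)>1\}.$$
The set $\{(x,v)\in TM:\tau(x,v,0)=1\}$ is compact. So for $v\in\partial I(x)$ there is $\ell\in T_xM$ with
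$$\tau(x,v',0)\le1+\langle\ell,v'-v\rangle+C|v'-v|^2\qquad(|v'-v|\le r_0),$$
where $C$ and $r_0>0$ are uniform.

The homogeneity $\tau(x,\lambda v,0)=1/\lambda$ forces $\langle\ell,v\rangle=-1$. Hence $|\ell|\ge1/\operatorname{diam}(M,g)$. The vector $\nu=-\ell/|\ell|$ then has the required property for $|v'-v|\le r_0$. For $|v'-v|>r_0$, the inequality holds with constant $1/r_0$. ∎

## 6. Proof of Proposition E

By Lemmas 1 and 3, the cone lies in $\mathcal R$ for small $t_A$, and its minimizers have bounded $\theta$. By the proof of Lemma 3, the initial velocity $v$ is a $C^1$ function of $(t,x,\bar v,u)$ with bounded derivatives, where $\bar v=(y-x)/t$.

Put $\tilde h(t,x,b,u)=h(t,x,x+b,u)$. By (14) and (1),
$$\tilde h_t=-H,\qquad \tilde h_b=p(t),$$
$$\tilde h_x=p(t)-\mu p(0)=\int_0^te^{\int_s^tL_u}L_x\,ds,\qquad \tilde h_u=\mu-1=\int_0^te^{\int_s^tL_u}L_u\,ds.$$
Substituting $s=t\sigma$, we find
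$$(\tilde h_t,\tilde h_b)=F_1(t,x,b/t,u),\qquad(\tilde h_x,\tilde h_u)=tF_2(t,x,b/t,u),$$
where $F_1,F_2$ and their first derivatives are bounded.

Thus the second derivatives of $\tilde h$ are $O(1/t)$ in the variables $(t,b)$ and $O(t)$ in the variables $(x,u)$. The mixed ones are $O(1)$. Young's inequality gives (3).

Next,
$$tD_y^2h=\partial_vp_\theta(t)\,(\partial_v\bar v)^{-1}=L_{vv}(x,v,u)+o(1).$$
Since $v=\bar v+O(t)$, this proves (4).

Finally, (14) gives $U_t=-H(y,U_y,U)$. Differentiating in $t$ and in $y$, we get
$$h_{tt}=D_y^2h[H_p,H_p]+H_p\cdot H_x+H_u(p\cdot H_p+H).$$
The last two terms are bounded, and $H_p=\bar v+O(t)$. So (4) implies (5), after decreasing $t_A$. ∎

## 7. Sharpness

**Proof of Theorem B(c).** Let $n=1$ and $0<\beta\le2$. Take
$$L=\tfrac12v^2-P(x),\qquad P(x)=\int_0^xs\,e^{-|s|^\beta}\,ds.$$
The potential is nonnegative and bounded, so (L1)–(L3) hold. Since $P''=(1-\beta|x|^\beta)e^{-|x|^\beta}$, we have $L\in C^{2,\beta}_{\rm loc}$ for $\beta\le1$, and $L\in C^{3,\beta-1}_{\rm loc}$ for $\beta>1$.

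Write $\tau(v)=\tau(0,v,0)$. At $v=0$, the derivative $\partial_v\xi(t)=\sin t$ vanishes at $t=\pi$. So $\tau(0)\le\pi$ by Theorem A(a). We claim that
$$\tau(v)\ge\pi+c|v|^\beta\qquad\text{for small }v\ne0.\tag{19}$$

By symmetry, assume $v>0$. The extremal solves $\ddot\xi+a\xi=0$, where $a(s)=e^{-|\xi(s)|^\beta}\le1$. By Sturm comparison, its first positive zero $T$ is at least $\pi$. Conservation of energy gives $|\dot\xi|\le v$. By variation of constants,
$$\xi(s)=v\sin s+\int_0^s\sin(s-r)\,(1-a(r))\,\xi(r)\,dr.$$
Hence $\xi(s)=v\sin s+O(v^{1+\beta})$ on $[0,\pi]$, and
$$\xi(\pi)=v^{1+\beta}\Big(\int_0^\pi\sin^{2+\beta}r\,dr+o(1)\Big).$$
As $|\dot\xi|\le v$, it follows that $T\ge\pi+cv^\beta$.

It remains to show that $\xi$ minimizes on $[0,t]$ for every $t<T$. The potential $P$ is a concave function of $x^2$, so
$$P(\xi+w)-P(\xi)\le\tfrac12a\,(2\xi w+w^2).$$
If $w(0)=w(t)=0$, the change of action is therefore at least
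$$\int_0^t(\dot\xi\dot w-a\xi w)+\frac12\int_0^t(\dot w^2-aw^2)=\frac12\int_0^t\Big(\dot w-\frac{\dot\xi}{\xi}w\Big)^2\ge0.$$
Here the first integral is zero, and the boundary term $w^2\dot\xi/\xi$ vanishes at both ends. This proves (19).

With $\beta=\alpha$, (19) rules out any larger Hölder exponent in B(a). With $\beta=1+\alpha$, it gives
$$\tau(v)+\tau(-v)-2\tau(0)\ge2c|v|^{1+\alpha},$$
which rules out any larger exponent in (2). In particular, semiconcavity with linear modulus can fail for $C^{3,\alpha}$ Lagrangians, for every $\alpha<1$. ∎

Three further examples show the limits of the other statements.

1. **Semiconcavity cannot be improved to differentiability.** On the flat torus $\mathbb R^2/\mathbb Z^2$, the cut time is $1/(2\max(|v_1|,|v_2|))$.

2. **The threshold in (5) has the right order.** For $L=\frac12|v|^2+u$,
$$U=e^tu+\frac{|y-x|^2}{2(1-e^{-t})}.$$
At $u=-1$ this gives $h_{tt}=-e^t+(1+o(1))|y-x|^2t^{-3}$. It is negative for small $t$ when $|y-x|\le\frac12t^{3/2}$.

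3. **The bound on $x$ in Proposition E is necessary.** This bound is implicit in [CHW], whose constants depend on a compact set containing the minimizers. For $L=\frac12v^2+\cos(x^2)$, the rest points $x_j=\sqrt{2\pi j}$ have $\tau(x_j,0,u)\le\pi/(2x_j)\to0$.

## References

[An] B. Andrews, *Noncollapsing in mean-convex mean curvature flow*, Geom. Topol. 16 (2012).

[Br] S. Brendle, *A sharp bound for the inscribed radius under mean curvature flow*, Invent. Math. 202 (2015).

[CCHW] P. Cannarsa, W. Cheng, J. Hong, W. Wei, *On the cut locus of Hamilton–Jacobi equations I: structure and propagation via the touching approach*, arXiv:2609.02879.

[CCJWY] P. Cannarsa, W. Cheng, L. Jin, K. Wang, J. Yan, *Herglotz' variational principle and Lax–Oleinik evolution*, J. Math. Pures Appl. 141 (2020).

[CCS] Q. Cai, W. Cheng, T. Shi, *Generalized Hamiltonian gradient flow of contact type II: singularities, cut locus, and controllability*, arXiv:2611.01911.

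[CCWY] P. Cannarsa, W. Cheng, K. Wang, J. Yan, *Herglotz' generalized variational principle and contact type Hamilton–Jacobi equations*, arXiv:1804.03411.

[CF] P. Cannarsa, H. Frankowska, *From pointwise to local regularity for solutions of Hamilton–Jacobi equations*, Calc. Var. Partial Differential Equations 49 (2014).

[CHW] W. Cheng, S. Hu, K. Wang, *Generalized Hamiltonian gradient flow of contact type I: regularity of the fundamental solutions*, arXiv:2608.16846.

[CM] G. Crasta, A. Malusa, *The distance function from the boundary in a Minkowski space*, arXiv:math/0612226.

[CMS] D. Cordero-Erausquin, R. McCann, M. Schmuckenschläger, *A Riemannian interpolation inequality à la Borell, Brascamp and Lieb*, Invent. Math. 146 (2001).

[CR] M. Castelpietra, L. Rifford, *Regularity properties of the distance functions to conjugate and cut loci for viscosity solutions of Hamilton–Jacobi equations and applications in Riemannian geometry*, ESAIM Control Optim. Calc. Var. 16 (2010).

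[FRV] A. Figalli, L. Rifford, C. Villani, *Tangent cut loci on surfaces*, Differential Geom. Appl. 29 (2011).

[IT] J. Itoh, M. Tanaka, *The Lipschitz continuity of the distance function to the cut locus*, Trans. Amer. Math. Soc. 353 (2001).

[LN] Y. Y. Li, L. Nirenberg, *The distance function to the boundary, Finsler geometry, and the singular set of viscosity solutions of some Hamilton–Jacobi equations*, Comm. Pure Appl. Math. 58 (2005).

[Me] A. Metsch, *Lipschitz continuity of the cut time for globally hyperbolic spacetimes*, arXiv:2607.14374.

[OA] OpenAI, *Global support and convex injectivity domains under weak MTW*, preprint, September 2026, github.com/openai/math.
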